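# Reducible fibre products of curves of bounded genus and the exceptional set in Hilbert's irreducibility theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to exceptions of bounded degree, the structure of all minimally reducible pairs of covers of $\mathbb P^1$ of bounded genus, over any field of characteristic zero. In genus zero this is the Davenport–Lewis–Schinzel problem on the reducibility of $f(x)-g(y)$, for arbitrary rational functions. We deduce a description of the rational values with reducible fibre, for any cover over any number field. No assumption is made on composition factors, monodromy or ramification.

## 1. Introduction

Let $k$ be a field of characteristic $0$. A *cover* is a nonconstant morphism $f:X\to\mathbb P^1$ over $k$, where $X$ is a smooth, projective, geometrically irreducible curve. Its *genus* is that of $X$. A cover $h$ is a *left factor* of $f$ if $f=h\circ f_1$ over $k$, and is *proper* if $\deg f_1>1$.

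A pair of covers $f:X\to\mathbb P^1$, $g:Y\to\mathbb P^1$ is *reducible* if its fibre product is reducible over $k$. For rational functions, this means that the numerator of $f(x)-g(y)$ is reducible. A reducible pair is *minimal* if it becomes irreducible when either member is replaced by any proper left factor. Thus a pair is reducible exactly when its members have left factors forming a minimal pair.

Two classical problems ask for the minimal pairs. One is the Davenport–Lewis–Schinzel problem [DLS]. The other is to describe, for a number field $k$ and up to a finite set, the exceptional set of Hilbert's irreducibility theorem,
$$\operatorname{Red}_f(k)=\{a\in k: f^{-1}(a)\text{ is reducible over }k\}.$$

### Previous results

- Müller [M] gave finiteness criteria for integral exceptional values. König [K1] proved Müller's conjecture on integral specializations of Thue polynomials over $\mathbb Q$.
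- Rational values have been treated for indecomposable maps of large degree; see Monderer–Neftin [MN] and the survey in [BKN, §1]. König and Neftin [KN] treated compositions of polynomials in which every indecomposable factor has nonsolvable monodromy.
- Behajaina, König and Neftin [BKN], building on work of Fried [F], classified the minimal pairs of *polynomials*. They describe the variants for more general rational maps as wide open.
- König [K2], building on [BKN], determined the *integral* exceptional values of all polynomials over $\mathbb Q$. Over general number fields he conjectured that the minimal pairs consisting of a polynomial and a rational function with at most two poles form a finite, explicit list.

### New results

The members of a minimal pair have the same Galois closure over $k(t)$ (see §2). Let $A$ be its Galois group and $G\trianglelefteq A$ the geometric Galois group. Let $U,D\le A$ be the subgroups fixing $k(X)$ and $k(Y)$.

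**Theorem 1.1.** *For every $\gamma\ge0$ there is a constant $C(\gamma)$ such that every minimal pair of covers of genus at most $\gamma$, over any field of characteristic $0$, satisfies one of the following.*

1. *$|G|\le C(\gamma)$. In particular, both degrees are at most $C(\gamma)$.*
2. *The Galois closure has genus at most $1$, and $G=C_p^d\rtimes C_e$ with $C_e$ acting faithfully. Here $p\ge7$ is prime, $d\in\{1,2\}$ and $e\in\{1,2,3,4,6\}$.*
3. *For some $\ell\ge10$ and $r\in\{1,2,4\}$,*
$$\operatorname{Alt}(\ell)^r\le G\le A\le \operatorname{Sym}(\ell)\wr\operatorname{Sym}(r),$$
*and $A$ is transitive on the natural set $\Lambda$ of $r\ell$ points. Each of $U,D$ is the stabilizer of a subset of $\Lambda$ of size $1$ or $2$, and is transitive on that subset. If these subsets meet $r_U$ and $r_D$ of the $r$ blocks, then $r\mid r_Ur_D$.*

The rational functions in type 2 are those of power, Chebyshev and Lattès type. In type 3, each cover is obtained by adjoining a root, or an unordered pair of roots, of one polynomial of degree $r\ell$ over $k(t)$. All three values of $r$ occur for $\gamma=1$ and arbitrarily large $\ell$ (§7).

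Fix the absolute constant $C=\max(C(1),6)$.

**Corollary 1.2.** *Suppose $f,g\in\mathbb C(x)$ are nonconstant and have no left factor of degree in $[2,C]$. Then $f(x)-g(y)$ is reducible if and only if either*

- *$f$ and $g$ have a common left factor of degree greater than $1$; or*
- *one has a left factor $w$ of degree $\ell>C$ with monodromy $\operatorname{Alt}(\ell)$ or $\operatorname{Sym}(\ell)$, and the other has as a left factor the cover parametrizing unordered pairs in the fibres of $w$.*

**Theorem 1.3.** *Let $f$ be a cover of genus at most $\gamma$, where $\gamma\ge1$, over a number field $k$. Up to a finite set, $\operatorname{Red}_f(k)$ is the union of the sets $g(Y(k))$, taken over the finitely many minimal pairs $(h,g)$ with $h$ a left factor of $f$ and $g$ of genus at most $1$. These pairs are as in Theorem 1.1.*

*In particular, for all but finitely many $a\in\operatorname{Red}_f(k)$, the fibre over $a$ is already reducible for a left factor that is a composition of at most $\max(4,\log_2C(\gamma))$ indecomposable maps.*

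For polynomials this takes a concrete form.

**Theorem 1.4.** *Let $k$ be a number field and $f\in k[x]$ nonconstant. For all but finitely many $a\in k$, the polynomial $f(x)-a$ is reducible if and only if $f=h\circ f_1$ with $h,f_1\in k[x]$ and one of the following holds:*

- *(a) $\deg h\le C$ and $h(x)-a$ is reducible;*
- *(b) $h$ is indecomposable, $\deg h>1$, and $a\in h(k)$;*
- *(c) $\deg h>C$, the polynomial $h(x)-a$ has a quadratic factor, and $h=u$ or $h=q\circ u$ with $u$ indecomposable and $q$ quadratic.*

*If $a$ ranges over a ring of $S$-integers of $k$, then (c) can be omitted.*

The proof shows that a minimal pair consisting of a polynomial and a function with at most two poles is either trivial or has degrees at most $C$. This establishes the boundedness of degree conjectured in [K2].

**Corollary 1.5.** *There are absolute constants $n_0,n_1$ such that the following hold over every number field $k$.*

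- *(a) Let $f\in k[x]$ have degree at least $2$, and let $n\ge n_0$. For all but finitely many $a\in k$, if $f^{\circ n_0}(x)-a$ is irreducible then so is $f^{\circ n}(x)-a$.*
- *(b) Let $H\in k[t,x]$ be a form of degree $n\ge n_1$, not divisible by $t$. Suppose that over $\bar k$ it is not a proper power and has at least three distinct linear factors. Then $H(t_0,x)-1$ is reducible for only finitely many $t_0\in k$.*

Part (b) is the analogue of König's theorem [K1] for all elements of a number field. Three factors are needed, since $x^a(x-t)^b=1$ is a rational curve when $\gcd(a,b)=1$.

We do not compute the constants or list the pairs of type 1. For pairs of polynomials, and for integral values over $\mathbb Q$, the results of [BKN] and [K2] are therefore more precise in small degree.

### Tools

Besides the theorems of Faltings and Siegel and standard finite group theory, we use the following result. It is our only use of the classification of finite simple groups.

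**Theorem NZ** (Neftin–Zieve [NZ, Theorem 1.1 and Remark 1.3]). *Let $X\to X'$ be an indecomposable morphism of complex curves with nonsolvable monodromy group $M$. Suppose its degree is sufficiently large in terms of the genus of $X$. Then either $M$ is $\operatorname{Alt}(\ell)$ or $\operatorname{Sym}(\ell)$ acting on points or on $2$-subsets, or $\operatorname{Alt}(\ell)^2<M\le\operatorname{Sym}(\ell)\wr C_2$ in the product action of degree $\ell^2$.*

We also use the *Lazard correspondence* [Kh, Chapter 10]. A finite $p$-group of class less than $p$ carries a canonical Lie ring structure, in which the group law is the Baker–Campbell–Hausdorff formula. Subgroups are Lie subrings, and automorphisms are Lie ring automorphisms.

The plan is to control the generalized Fitting subgroup of $G$. The genus restricts the orbits of its normal subgroups, and minimality turns bounds on orbits into bounds on orders. Throughout, *bounded* means bounded in terms of $\gamma$ alone.

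## 2. Normal subgroups attached to a minimal pair

Fix a minimal pair of genus at most $\gamma$. Let $L/k(t)$ be the Galois closure of a compositum of $k(X)$ and $k(Y)$, with group $A$. Put $\Omega=A/U$ and $\Phi=A/D$, with base points $x_0$ and $y_0$. Minimality says
$$UD\ne A,\qquad U'D=UD'=A\quad\text{whenever }U'>U,\ D'>D.\tag{1}$$

If $N\trianglelefteq A$ lies in $U$, then $U(ND)=UD$, so $N\le D$. By symmetry, $U$ and $D$ have the same core, which is therefore trivial. So $L$ is the Galois closure of each cover, as observed by Fried [F]. The group $G=\operatorname{Gal}(L\bar k/\bar k(t))$ is transitive on $\Omega$ and on $\Phi$.

Let $W$ be the curve with function field $L\bar k$, and put $U_0=U\cap G$. If $U_0\le M_1\le M\le G$, then $W/M_1$ has genus at most $\gamma$. The monodromy group of $W/M_1\to W/M$ is the group induced by $M$ on $M/M_1$. All these curves are defined over a finitely generated field, so we may treat them as complex curves.

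**Lemma 2.1.** *Let $1\ne N\trianglelefteq A$.*

- *(a) $D$ is transitive on the set of $N$-orbits in $\Omega$, but the stabilizer in $D$ of an $N$-orbit is intransitive on that orbit. Also, $A$ is transitive on the pairs $(Nx,Ny)$ with $x\in\Omega$, $y\in\Phi$.*
- *(b) No nontrivial normal subgroup of $A$ has order prime to $|N|$.*
- *(c) There is an $A$-orbit $\Theta$ of irreducible characters of $N$, with trivial common kernel, such that for all $x\in\Omega$ and $y\in\Phi$ some $\theta\in\Theta$ occurs in both $\mathbb C[Nx]$ and $\mathbb C[Ny]$.*
- *(d) If the $N$-orbits on $\Omega$ and $\Phi$ have lengths $a$ and $b$, then $|N|\le(a!)^{ab}$.*

*Proof.* (a) Since $U$ is core-free, $UN>U$. So $UND=A\ne UD$, which gives all three assertions.

(b) By (a), a $D$-orbit $\Sigma\subset\Omega$ meets all $N$-orbits in the same number of points. So the denominator of $|\Sigma|/|\Omega|\in(0,1)$ divides the order of every nontrivial normal subgroup.

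(c) As $UD\ne A$, the modules $\mathbb C[\Omega]$ and $\mathbb C[\Phi]$ share a nontrivial irreducible constituent $V$. If $K$ is its kernel, then $V$ occurs in $\mathbb C[A/UK]$. Thus $UKD\ne A$, and $K=1$. By Clifford's theorem, the constituents of $V|_N$ form an $A$-orbit $\Theta$ with trivial common kernel.

Choose nonzero $v\in V^U$ and $w\in V^D$, and an invariant inner product on $V$. By irreducibility, $\langle\alpha v,w\rangle\ne0$ for some $\alpha\in A$. So for some $\theta\in\Theta$, both $\alpha v$ and $w$ have nonzero $\theta$-isotypic components. These components are fixed by $N_{\alpha x_0}$ and $N_{y_0}$ respectively. Frobenius reciprocity gives the assertion for $(\alpha x_0,y_0)$, and (a) gives it for all pairs.

(d) Let $\Theta_x,\Theta_y\subseteq\Theta$ consist of the characters occurring in $\mathbb C[Nx]$ and $\mathbb C[Ny]$. By (c), $|\alpha\Theta_x\cap\Theta_y|\ge1$ for every $\alpha\in A$. Averaging over $\alpha$ gives $|\Theta|\le|\Theta_x||\Theta_y|\le ab$. Each $\theta\in\Theta$ has kernel of index at most $a!$, and these kernels intersect trivially. ∎

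Part (d) plays the role of the diagonality theorem for polynomials in [BKN]. The next lemma is an analogue of Capelli's theorem on $x^n-a$.

**Lemma 2.2.** *Let $Z$ be an abelian normal $p$-subgroup of $A$ that induces a group of rank at most $\rho$ on $Zx_0$. Then $Z$ has exponent at most $p^{2\rho^2+1}$. If $\rho\le2$ and $p\ge5$, then $Z$ is elementary abelian.*

*Proof.* Write $Z$ additively, and suppose it has exponent $p^{j+1}$. Identify $Zx_0$ with $O=Z/Z_{x_0}$. The stabilizer of this orbit in $D$ induces a group $B$ of affine maps of $O$. By Lemma 2.1(a), applied to $p^jZ$ and to $Z$, the group $B$ is transitive on $O/p^jO$ but not on $O$.

Suppose $j>2\rho^2$. Let $B_0\le B$ consist of the maps whose linear part is trivial on $O/p^2O$. It has index at most $p^{2\rho^2}$. Put
$$B_i=\{b\in B_0:b(0)\in p^iO\},\qquad O_i=p^iO/p^{i+1}O.$$
The map $b\mapsto b(0)$ induces a homomorphism $B_i\to O_i$ with kernel $B_{i+1}$. Call its image $I_i$.

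The $B_0$-orbit of $0$ in $O/p^jO$ has size $\prod_{i<j}|I_i|$. Hence $\prod_{i<j}[O_i:I_i]\le p^{2\rho^2}$, and $I_i=O_i$ for some $i<j$. For any $m$ and $b\in B_m$ we have $b^p(0)\equiv p\,b(0)\pmod{p^{m+2}O}$, so $I_{m+1}\supseteq pI_m$. Therefore $I_m=O_m$ for all $m\ge i$. Thus $B_j$ is transitive on $p^jO$, and $B$ is transitive on $O$, a contradiction.

Now let $\rho\le2$ and $p\ge5$, and suppose $Z$ is not elementary. Replacing $Z$ by its $p^2$-torsion, we may assume $j=1$. A Sylow $p$-subgroup of $B$ is still transitive on $O/pO$, so we may assume $B$ is a $p$-group.

Let $\Pi=OB=O\rtimes\Pi_0$, where $\Pi_0$ fixes $0$. The $p$-group $\Pi_0$ acts faithfully on $O$, and $|O|\le p^4$. So $\Pi$ has class at most $4<p$, and the Lazard correspondence applies. Any two subgroups satisfy
$$|H_1H_2|=|H_1||H_2|/|H_1\cap H_2|=|H_1+H_2|.$$
Transitivity on $O/pO$ therefore gives $B+\Pi_0+pO=\Pi$. Since $pO\subseteq p\Pi$, Nakayama's lemma gives $B+\Pi_0=\Pi$. Hence $B\Pi_0=\Pi$, and $B$ is transitive on $O$, a contradiction. ∎

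## 3. Covers with a transitive normal subgroup

In this section $X\to X'$ is a morphism of complex curves of degree $n$, with $g_X\le\gamma$. Let $M$ be its monodromy group and $\sigma_1,\dots,\sigma_b$ its branch cycles. For $\sigma\in M$, let $\operatorname{fpr}(\sigma)$ be the proportion of fixed points, and put $\iota(\sigma)=1-(\text{number of cycles of }\sigma)/n$. The Riemann–Hurwitz formula reads
$$\frac{2g_X-2}{n}=2g_{X'}-2+\sum_i\iota(\sigma_i).\tag{2}$$

Call the morphism *special* if its Galois closure has genus at most $1$. In that case $M$ is $\operatorname{Alt}(4)$, $\operatorname{Sym}(4)$ or $\operatorname{Alt}(5)$, or it has a normal abelian subgroup of rank at most $2$ with cyclic quotient of order $1,2,3,4$ or $6$.

The first lemma is the standard fixed point ratio argument, as in [GT].

**Lemma 3.1.** *If $n\ge600\gamma$ and $\operatorname{fpr}(\sigma)\le1/100$ for all $\sigma\ne1$, then the morphism is special.*

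*Proof.* If $\sigma_i$ has order $e_i$, the orbit-counting lemma gives $\iota(\sigma_i)\ge0.99(1-1/e_i)$. If the Galois closure has genus at least $2$, Hurwitz's bound gives $2g_{X'}-2+\sum(1-1/e_i)\ge1/42$. The right side of (2) is then at least $0.99/42-0.02=1/280$. This contradicts $n\ge600\gamma$. ∎

**Lemma 3.2.** *Suppose $M$ has a nontrivial transitive normal $p$-subgroup $Q$ of class at most $5$, where $p\ge\max(500,600\gamma)$. Then the morphism is special. In particular, $Q$ is abelian of rank at most $2$.*

*Proof.* Let $\sigma\ne1$ fix a point $\omega$. Put $J=Q_\omega$, and let $\alpha$ be conjugation by $\sigma$. Then $\sigma$ fixes $q\omega$ exactly when $q^{-1}\alpha(q)\in J$.

View $Q$ as a Lie ring and write $q=\sum\lambda_iq_i$, where the $q_i$ are additive generators. By the Baker–Campbell–Hausdorff formula, $q^{-1}\alpha(q)$ is a polynomial in the integers $\lambda_i$, of degree at most $5$ and with coefficients in $Q$. Not all coefficients lie in $J$, because $\sigma\ne1$.

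On the additive group generated by $J$ and these coefficients, choose a nonzero homomorphism to $\mathbb F_p$ that vanishes on $J$. Applying it gives a nonzero polynomial over $\mathbb F_p$, of degree at most $5$, which vanishes whenever $\sigma$ fixes $q\omega$. By the Schwartz–Zippel bound, $\operatorname{fpr}(\sigma)\le5/p\le1/100$. Now apply Lemma 3.1. ∎

**Lemma 3.3.** *Suppose $M$ has a transitive normal subgroup $N\cong S^m$, where $S$ is simple, possibly abelian. Then $m$ is bounded in terms of $\gamma$ and $|S|$.*

*Proof.* **Step 1: a length function.** We construct $\|\cdot\|:M\to\mathbb Z_{\ge0}$ that is subadditive, is invariant under inversion and conjugation, and has two further properties.

- (L1) For $\sigma\ne1$, we have $\operatorname{fpr}(\sigma)\le\eta^{\max(1,\|\sigma\|)}$, where $\eta<1$ depends only on $|S|$.
- (L2) Elements of total length at most $s$ generate a subgroup of index at least $2^{m-s}$.

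If $S=C_p$, then $M$ acts on $\mathbb F_p^m$ by affine maps. Let $\|\sigma\|$ be the dimension of the span of all vectors $\sigma(v)-v$. Then $\operatorname{fpr}(\sigma)$ is $0$ or $p^{-\|\sigma\|}$. A subgroup as in (L2) has orbits of size at most $p^s$. So both properties hold.

If $S$ is nonabelian, write $N=S_1\times\dots\times S_m$. Let $\|\sigma\|$ be the number of factors not centralized by $\sigma$. A subgroup as in (L2) centralizes at least $m-s$ factors, so it meets their product trivially. This proves (L2).

For (L1), we may assume that $\sigma\ne1$ fixes a point $\omega$. Then $\sigma$ does not centralize the transitive group $N$, so $\|\sigma\|\ge1$. The group $J=N_\omega$ contains no $S_i$. We choose sets $I_i\ni i$ of size at most $2$, with each index in at most two of them, so that the projection of $J$ to $\prod_{j\in I_i}S_j$ does not contain $S_i$.

If $J$ does not project onto $S_i$, take $I_i=\{i\}$. Let $J_i$ denote the kernel of $J\to S_i$, and partition the remaining indices according to $J_i$. No class is a singleton $\{i\}$. Otherwise every $J_j$ with $j\ne i$ would map onto $S_i$. So would their iterated commutator, giving $S_i\le J$. Order each class cyclically, and let $I_i$ consist of $i$ and its successor.

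Now choose $\nu\in N$ uniformly at random. The point $\nu\omega$ is fixed by $\sigma$ exactly when $\nu^{-1}\sigma\nu\sigma^{-1}\in J$. For each $S_i$ not centralized by $\sigma$, consider the necessary condition obtained by projecting to the coordinates in $I_i$. The elements $\nu^{-1}\sigma\nu\sigma^{-1}$ generate $[N,\sigma]\trianglelefteq N$, which contains $S_i$. So this condition fails for some $\nu$.

Each condition involves at most four coordinates of $\nu$, so it fails with probability at least $|S|^{-4}$. Each coordinate is involved in at most four conditions. We can therefore select at least $\|\sigma\|/13$ conditions involving disjoint sets of coordinates. They are independent, so (L1) holds with $\eta=(1-|S|^{-4})^{1/13}$.

**Step 2: a limiting argument.** Suppose there is a sequence of such morphisms with $S$ fixed and $m\to\infty$. Then $n\to\infty$. By (L1), $\iota(\sigma)\ge(1-\eta)/2$ for $\sigma\ne1$. If $g_{X'}\ge1$ and $n$ is large, (2) forces an unramified morphism of curves of genus $1$, and then $m\le2$. So we may assume $X'=\mathbb P^1$. Then
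$$\sum_i\iota(\sigma_i)=2+o(1),\tag{3}$$
and the number $b$ of branch points is bounded.

Pass to a subsequence with $b$ constant. Each $M$ is a quotient of $\Gamma=\langle s_1,\dots,s_b\mid s_1\cdots s_b=1\rangle$, via $s_i\mapsto\sigma_i$. By a diagonal argument, we may assume that for each element of $\Gamma$ the lengths of its images are either bounded or tend to infinity. The elements of the first kind form a normal subgroup $\Gamma_0$. Let $e_i\le\infty$ be the order of $s_i$ in $\Gamma/\Gamma_0$. When $e_i$ is finite, we may assume that $\sigma_i^{e_i}$ is either always trivial or never trivial.

If $s_i^j\notin\Gamma_0$, then by (L1) the proportion of points in $\sigma_i$-cycles of length $j$ tends to $0$. Also, $1-\iota(\sigma_i)$ is the average, over all points, of the reciprocal of the cycle length. Hence
$$\liminf\iota(\sigma_i)\ge1-1/e_i.$$
This inequality is strict if $e_i<\infty$ and $\sigma_i^{e_i}\ne1$. Indeed, a proportion at least $1-\eta-o(1)$ of the points then lie in cycles of length at least $2e_i$. By (3), $\sum(1-1/e_i)\le2$.

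If this sum equals $2$, then each $\sigma_i$ has order at most $e_i$. So the morphisms are special, which bounds $m$.

If the sum is less than $2$, then $\Gamma/\Gamma_0$ is finite cyclic or a quotient of a spherical triangle group. So $\Gamma_0$ has finite index and is finitely generated. Its image in $M$ has bounded index and is generated by elements of bounded total length. By (L2), this again bounds $m$. Both cases contradict $m\to\infty$. ∎

## 4. Large components

Return to the minimal pair. A *component* of $G$ is a quasisimple subnormal subgroup, and distinct components commute [A, §31]. Let $K_1,\dots,K_r$ be an $A$-conjugacy class of components. Put $N=K_1\cdots K_r$ and $S_i=K_i/Z(K_i)\cong S$.

When $S\cong\operatorname{Alt}(\ell)$ with $\ell\ge10$, let $\Lambda_i$ be the set of the $\ell$ subgroups of index $\ell$ in $S_i$. Then $A$ acts transitively on $\Lambda=\bigsqcup\Lambda_i$ by conjugation. We call the $\Lambda_i$ *blocks*.

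**Proposition 4.1.** *There is a constant $c_1(\gamma)$ with the following property. If $|S|>c_1$ and $K_1\not\le U$, then $S\cong\operatorname{Alt}(\ell)$ with $\ell\ge10$, and $U$ has an orbit of size at most $2$ on $\Lambda$ that meets $\Lambda_1$. The same holds for $D$.*

*Proof.* **Step 1: the geometric stabilizer.** Let $N_1$ be the product of the $U_0$-conjugates of $K_1$. Then $U_0Z(N_1)\ne U_0N_1$. Otherwise $N_1=(U_0\cap N_1)Z(N_1)$, and taking commutator subgroups gives $N_1\le U_0$.

Choose a maximal subgroup $M_1$ of $U_0N_1$ containing $U_0Z(N_1)$. The morphism $W/M_1\to W/U_0N_1$ is indecomposable, and its source has genus at most $\gamma$. Its monodromy group has $N_1/Z(N_1)$ as a minimal normal subgroup, so its degree is large when $|S|$ is large. By Theorem NZ, $S\cong\operatorname{Alt}(\ell)$, and $M_1$ stabilizes a subset of $\Lambda$ of size at most $2$ meeting $\Lambda_1$.

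So $U_0$ has an orbit of size at most $2$ meeting $\Lambda_1$. Let $\pi$ be the $U$-orbit containing it. Since $U_0\trianglelefteq U$, all $U_0$-orbits in $\pi$ have size at most $2$. Split $\pi$ into its nonempty parts $\pi_1,\dots,\pi_m$ lying over the different $U_0$-orbits of blocks. These parts are permuted transitively by $U$, and each meets one or two blocks.

**Step 2: each part has at most two points.** Put $M=U_0N$. Call a subset of $\Lambda$ *excessive* if it consists either of three or four points in one $U_0$-invariant block, or of two points in each of two blocks forming a $U_0$-orbit.

The $N$-orbit of an excessive set is a primitive $M$-set that does not appear in Theorem NZ. So for $c_1$ large, the corresponding curve has genus at least $\gamma+5$. In particular, no excessive set is $U_0$-invariant. A part $\pi_i$ with three or more points would contain a $U_0$-invariant excessive set. Hence $|\pi_i|\le2$.

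**Step 3: $\pi$ has at most two points.** Suppose $|\pi|\ge3$. Put $s=3$ if $|\pi_1|=1$, and $s=2$ if $|\pi_1|=2$. Then $m\ge s$. Let $O_i$ be the $N$-orbit of $\pi_i$. These are $M$-sets of equal size.

A finite $M$-set $O$ defines a smooth, possibly disconnected, projective curve over $W/M$. Its Euler characteristic is
$$\chi(O)=|O|\chi_0+\sum_j(\text{number of cycles of }\sigma_j\text{ on }O).$$
Here the $\sigma_j$ are branch cycles of $W\to W/M$, and $\chi_0$ is the Euler characteristic of $W/M$ with the branch points removed.

The number of cycles of an element is the average number of fixed points of its powers. Fixed point counts multiply on products, and $a_1\cdots a_s\le\frac1s\sum a_i^s$ for $a_i\ge0$. Therefore
$$\chi(O_1\times\dots\times O_s)\le\frac1s\sum_{i=1}^s\chi(O_i^{\,s}).\tag{4}$$

The $\pi_i$ lie over disjoint sets of blocks, so $N$ is transitive on $O_1\times\dots\times O_s$. Since $U_0$ fixes $(\pi_1,\dots,\pi_s)$, the left side of (4) is at least $2-2\gamma$.

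On the other hand, $O_i^{\,s}$ has at most five $M$-orbits. One of them maps, by taking unions, onto the orbit of an excessive set. Hence
$$\chi(O_i^{\,s})\le4\cdot2+2-2(\gamma+5)=-2\gamma,$$
contradicting (4). ∎

**Corollary 4.2.** *If $|S|>c_1$, then the pair is of type 3.*

*Proof.* If every $K_i$ lay in $U$ or in $D$, then $N=(N\cap D)(N\cap U)$, contrary to Lemma 2.1(a). So we may assume that $K_1$ lies in neither. Proposition 4.1 gives orbits $\pi_U$ and $\pi_D$ of $U$ and $D$, each of size at most $2$ and meeting $\Lambda_1$.

Let $U'$ and $D'$ be their stabilizers in $A$. Some $N$-translates of $\pi_U$ meet $\pi_D$ and some do not, so $U'D'\ne A$. By (1), $U=U'$ and $D=D'$. The kernel of $A$ on $\Lambda$ lies in $U$, so it is trivial.

Let $I_U$ and $I_D$ be the sets of blocks met by $\pi_U$ and $\pi_D$. By Lemma 2.1(a), the integer $|\alpha I_U\cap I_D|$ is independent of $\alpha\in A$. Its average is $r_Ur_D/r$. Thus $r$ divides $r_Ur_D$, which divides $4$. ∎

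## 5. Proof of Theorem 1.1

Let $E$ be the product of the components of $G$, and let $P$ be its Fitting subgroup. Both are normal in $A$, and
$$C_G(EP)\le EP\tag{5}$$
by [A, §31]. So $|G|$ is bounded if $|E|$ and $|P|$ are. By Corollary 4.2, we may assume that every component has simple quotient of order at most $c_1$.

### 5.1. The group $E$ is bounded

There are boundedly many possible simple quotients $S$, and each component has bounded order because Schur multipliers are finite. Fix $S$, and let $N$ be the product of all components with quotient $S$.

Apply Lemma 3.3 to $W/U_0Z(N)\to W/U_0N$. It shows that boundedly many of these components act nontrivially on the fibre. The others lie in $(U_0\cap N)Z(N)$, and so in $U_0$, since they are perfect. Thus $N$ has bounded orbits on $\Omega$, and likewise on $\Phi$. Lemma 2.1(d) bounds $|N|$, and hence $|E|$.

If $P=1$, we are done. Otherwise $P$ is a $p$-group for a single prime $p$, by Lemma 2.1(b). Let $p_0=p_0(\gamma)$ be a constant large enough for §§5.3–5.4, which do not depend on §5.2.

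### 5.2. The case $p\le p_0$

Let $Z\le P$ be abelian and normal in $A$, and let $N$ be its $p$-torsion. Lemma 3.3, applied to $W/U_0\to W/U_0N$, bounds the orbits of $N$ on $\Omega$. The same holds on $\Phi$, so $|N|$ is bounded by Lemma 2.1(d). Thus $Z$ has bounded rank, and by Lemma 2.2 it has bounded order.

Let $Q$ be a Thompson critical subgroup of $P$ [Go, Theorem 5.3.11]. It is characteristic in $P$, the quotient $Q/Z(Q)$ is elementary abelian, and $C_P(Q)=Z(Q)$. We have just bounded $|Z(Q)|$. Lemma 3.3 bounds the degree of $W/U_0Z(Q)\to W/U_0Q$. So $Q$ has bounded orbits on $\Omega$, and likewise on $\Phi$.

Lemma 2.1(d) now bounds $|Q|$. Since $C_P(Q)\le Q$, this bounds $|P|$. The pair is of type 1.

### 5.3. The case $p>p_0$

We may assume $p>|E|$. Then $E=1$ by Lemma 2.1(b), so $C_G(P)\le P$ by (5).

Let $Q$ be the fifth term of the upper central series of $P$. Apply Lemma 3.2 to $W/U_0\to W/U_0Q$ and to its analogue for $D$. On each of its orbits in $\Omega$ and $\Phi$, the group $Q$ induces an abelian group of rank at most $2$. So $Q$ is abelian, and it is elementary by Lemma 2.2.

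Let $V=\operatorname{Hom}(Q,\mathbb F_p)$. For $x\in\Omega$ and $y\in\Phi$, let $V_x,V_y\subseteq V$ be the annihilators of $Q_x,Q_y$. They have dimension $1$ or $2$, and depend only on the $Q$-orbits of $x$ and $y$. By faithfulness, the $V_x$ span $V$, and so do the $V_y$.

By Lemma 2.1, $A$ is transitive on the pairs $(V_x,V_y)$. Moreover, each $V_x\cap V_y$ meets a fixed $A$-orbit $\Theta$ of nonzero vectors spanning $V$.

**Suppose first that $V_x\subseteq V_y$ for some $x,y$.** The reverse inclusion is symmetric. The inclusion then holds for all $x,y$, so $V_y=V$. Thus $|Q|\le p^2$, and $Q$ is semiregular on $\Phi$. The upper central series of $P$ increases strictly until it reaches $P$, so $P=Q$.

If $1\ne\sigma\in G$ has a fixed point on $\Phi$, then $\sigma\notin P=C_G(P)$. So $\sigma$ fixes a proportion at most $1/p$ of each $P$-orbit. By Lemma 3.1, $W$ has genus at most $1$. Hence $G$ has a normal abelian subgroup with cyclic quotient of order $1,2,3,4$ or $6$. That subgroup must be $P$, and the pair is of type 2.

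### 5.4. The remaining configuration is impossible

In the remaining case, the $V_x$ and $V_y$ are lines in the projective space of $V$. Call them $X$-lines and $Y$-lines. Each $X$-line meets each $Y$-line in exactly one point, and $\dim V\ge3$. Call these intersection points *marked*. They form a single $A$-orbit spanning $V$, so no marked point is fixed by $A$.

**Step 1: $\dim V\le4$ and $P=Q$.** If two $X$-lines are skew, then all $Y$-lines lie in their span, and $\dim V=4$. Otherwise the $X$-lines are coplanar, or they have a unique common point $z$. In the latter case $z$ is fixed by $A$, so it is unmarked, and all $X$-lines lie in the span of $z$ and one $Y$-line. In both of these cases $\dim V=3$.

Thus $|Q|\le p^4$. Since $Q$ is the fifth term of the upper central series, $P=Q=C_G(P)$.

Note also that each $X$-line contains at least two marked points. Otherwise all $Y$-lines would pass through one marked point, which would then be fixed by $A$.

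**Step 2: there are at most $200^2$ marked points.** Since $P$ has rank at least $3$, the curve $W$ has genus at least $2$. By Lemma 3.1, some $1\ne\sigma\in G$ fixes more than $1/100$ of $\Omega$. On a $P$-orbit that it does not fix pointwise, $\sigma$ fixes a proportion at most $1/p$. So it fixes pointwise at least $1/200$ of the $P$-orbits.

If $\sigma\in P$, let $V'\subset V$ be its annihilator. Otherwise let $V'$ be its fixed space. In both cases $V'\ne V$, and $V_x\subseteq V'$ whenever $\sigma$ fixes $Px$ pointwise. So $V'$ contains at least $1/200$ of the $X$-lines.

Choose a $Y$-line not contained in $V'$. All $X$-lines in $V'$ meet it in the same point. Thus one marked point, and hence every marked point, lies on at least $1/200$ of the $X$-lines. It follows that a $Y$-line contains at most $200$ marked points. By symmetry, so does an $X$-line. Counting incidences between marked points and $X$-lines gives the claim.

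**Step 3: $[G:P]$ is bounded.** Let $G_1\trianglelefteq A$ be the subgroup of $G$ fixing every marked point. It has bounded index in $G$ and stabilizes every $X$-line. The group $G_1/P$ acts faithfully and diagonalizably on $V$. So $|G/P|$ is prime to $p$, for $p_0$ large.

The group $M=U_0G_1$ normalizes $P_{x_0}$. By the Schur–Zassenhaus theorem, $M=P\rtimes R$, where $R$ can be chosen to contain a complement to $P_{x_0}$ in $U_0$. Then $U_0\le P_{x_0}R$. The morphism
$$W/P_{x_0}R\longrightarrow W/M$$
has source of genus at most $\gamma$. Its monodromy group is $C_p^2\rtimes\bar R$, where $\bar R$ is the image of $R$ in $\operatorname{GL}(P/P_{x_0})$.

By Lemma 3.2, its Galois closure $W_1$ has genus at most $1$. As $C_p^2$ acts faithfully on $W_1$, the genus is $1$ and $C_p^2$ acts by translations. This subgroup is self-centralizing, so it contains all translations in the monodromy group. Hence $|\bar R|\le6$.

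Thus $G_1$ acts on each $V_x$ through a group of order at most $6$. At most three $X$-lines suffice to span $V$, so $[G_1:P]\le6^3$.

**Step 4: two elliptic curves in a Jacobian.** Put $W'=W/P$ and $E_1=W_1/P$. Then $E_1$ has genus $1$, and there is a morphism $\varphi_1:W'\to E_1$ of degree $d_1\le[G:P]$.

The Galois morphism $W\to W'$ identifies $V$ with a space of classes of $\mathbb F_p$-covers of $W'$. The classes in $V_{x_0}$ are the pullbacks of those given by the unramified morphism $W_1\to E_1$. Under the identification $H^1(W',\mathbb F_p)\cong\operatorname{Jac}(W')[p]$, we therefore have
$$V_{x_0}=\varphi_1^*\bigl(E_1[p]\bigr).$$
Likewise $V_{y_0}=\varphi_2^*(E_2[p])$, for a morphism $\varphi_2:W'\to E_2$ to an elliptic curve, of degree $d_2\le[G:P]$.

Since $V_{x_0}\cap V_{y_0}\ne0$, there are points $a_i\in E_i$ of order $p$ with $\varphi_1^*a_1=\varphi_2^*a_2$. Let $\psi=\varphi_{2*}\varphi_1^*:E_1\to E_2$, whose dual is $\hat\psi=\varphi_{1*}\varphi_2^*$. Then $\psi a_1=d_2a_2$ and $\hat\psi a_2=d_1a_1$. Hence
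$$p\mid d_1d_2-\deg\psi.$$

Let $\omega_i$ be a holomorphic differential on $E_i$ of $L^2$-norm $1$. The Cauchy–Schwarz inequality gives
$$0\le\deg\psi=|\langle\varphi_1^*\omega_1,\varphi_2^*\omega_2\rangle|^2\le d_1d_2.$$
By Step 3 we may assume $p>d_1d_2$. Then $\deg\psi=d_1d_2$, so the two pulled-back differentials are proportional.

Consequently $\varphi_1^*E_1$ and $\varphi_2^*E_2$ are the same elliptic curve in $\operatorname{Jac}(W')$. Both $V_{x_0}$ and $V_{y_0}$ have order $p^2$ and lie in its $p$-torsion, so they are equal. This contradiction completes the proof of Theorem 1.1. ∎

## 6. Applications

### Proof of Corollary 1.2

Both listed cases are clearly reducible. Conversely, pass to a minimal pair of left factors. Here $A=G$, and type 1 is excluded by hypothesis.

Let $N=C_p^d$ in type 2, and $N=\operatorname{Alt}(\ell)^r$ in type 3. The indices $[A:UN]$ and $[A:DN]$ are at most $6$, so by hypothesis both equal $1$. In type 2, $U$ and $D$ are then complements to $N$, and so are conjugate. In type 3 we get $r_U=r_D=r$. So either $U$ and $D$ are conjugate, or $r=1$ and they are the stabilizers of a point and of a $2$-subset. ∎

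### Proof of Theorem 1.3

The reduction is standard; see [KN, §2]. Outside a finite set, the fibre over $a\in k$ is reducible exactly when a decomposition group at $a$ is intransitive. Equivalently, $a$ is the image of a rational point on the curve attached to some intransitive subgroup of the arithmetic monodromy group of $f$.

There are finitely many such curves. Those with infinitely many rational points are geometrically irreducible and, by Faltings' theorem, have genus at most $1$. Each forms a reducible pair with $f$, and passing to a minimal pair $(h,g)$ of left factors can only enlarge its value set. Conversely, for any such minimal pair, all but finitely many elements of $g(Y(k))$ lie in $\operatorname{Red}_h(k)$, and hence in $\operatorname{Red}_f(k)$.

It remains to bound the composition length of $h$. In type 1 it is at most $\log_2C(\gamma)$. In type 2, $\deg h$ divides $ep^2$, so it has at most four prime factors. In type 3, with $N=\operatorname{Alt}(\ell)^r$, the group $U$ is maximal in $UN$ and $[A:UN]\le6$. ∎

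### Polynomials

Left factors of a polynomial over $k$ are polynomials over $k$ in suitable coordinates.

**Lemma 6.1.** *Let $(h,g)$ be a minimal pair, with $h$ a polynomial, $g$ of genus at most $1$, and $|G|>C$. Then one of the following holds.*

- *(a) $g$ is isomorphic to $h$, and $h$ is indecomposable.*
- *(b) The pair is of type 3 with $\Omega=\Lambda$ and $r\le2$. The set $\Phi$ consists of all $2$-subsets of $\Lambda$ if $r=1$, and of those meeting both blocks if $r=2$. The function $g$ has at least three poles.*

*Proof.* An inertia generator $\sigma$ at $\infty$ is a single cycle on $\Omega$, so it has order $|\Omega|$.

In type 2, $p$ divides $|\Omega|$, and $\sigma$ has a fixed point on $W$. Since $p\ge7$, the curve $W$ has genus $0$. So $G$ is $C_p$ or dihedral of order $2p$. Hence $|\Omega|=p$ and $A\le\operatorname{AGL}_1(p)$. The intransitive group $D$ therefore fixes a point, and by (1) it is conjugate to $U$. This gives (a).

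In type 3, suppose $U$ is the stabilizer of a $2$-subset. Then $\Omega$ is the edge set of a regular graph on $\Lambda$ of valency at least $\ell-1$. Since $\langle\sigma\rangle$ is edge-transitive, it has on $\Lambda$ either one orbit or two orbits of equal size. So $\sigma$ has order at most $r\ell<|\Omega|$, a contradiction.

Hence $\Omega=\Lambda$, $r_U=1$ and $r=r_D\le2$. If $D$ is a point stabilizer, we get (a). Otherwise $\Phi$ is as in (b), and $\sigma$ has at least $|\Phi|/(r\ell)\ge(\ell-1)/2>2$ cycles on it. ∎

*Proof of Theorem 1.4.* Each of (a), (b), (c) implies reducibility. For the converse, combine Theorem 1.3 with Lemma 6.1. In Lemma 6.1(b), the polynomial $h$ has the shape stated in (c). Since $D$ stabilizes a pair of roots, $h(x)-a$ has a quadratic factor for all but finitely many $a\in g(Y(k))$. Since $g$ has at least three poles, Siegel's theorem shows that $g(Y(k))$ contains only finitely many $S$-integers. ∎

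*Proof of Corollary 1.5(a).* The degrees of the left factors of a polynomial are closed under greatest common divisors. One left factor is a left factor of another exactly when its degree divides the other's [FM].

Let $h$ be a left factor of $f^{\circ n}$ as in Theorem 1.4, and put $d=\deg f$. The numbers $\gcd(\deg h,d^j)$, for $j=0,1,\dots$, increase strictly until they reach $\deg h$. They give a chain of left factors of $h$. Such a chain has at most $\log_2C$ steps in case (a), and at most two steps in the other cases, by Ritt's first theorem. So $h$ is a left factor of $f^{\circ n_0}$, where $n_0=\lceil\log_2C\rceil$. ∎

### Proof of Corollary 1.5(b)

Let $n>6C$, and put $f(x)=H(1,x)$. For $t_0\ne0$, the polynomial $H(t_0,x)-1$ is reducible exactly when $f(x)-t_0^{-n}$ is.

Suppose this happens infinitely often. By Theorem 1.3 and Faltings' theorem, there is a minimal pair $(h,g)$, with $h$ a left factor of $f$, such that the curve $z^n=g(y)$ has a geometric component $Y^+$ of genus at most $1$. Since $f$ is not a proper power, the multiplicities of the roots of $h$ have greatest common divisor $1$.

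The morphism $Y^+\to Y$ is cyclic. Its ramification index over a zero or pole of $g$ of order $e$ is $n/\gcd(n,e)$. We use the following standard fact.

> $(*)$ A cyclic morphism of degree greater than $6$, with source of genus at most $1$, is either unramified between curves of genus $1$, or has rational source and exactly two branch points, both totally ramified.

**Suppose $|G|\le C$.** Every zero and pole of $g$ is then a branch point with index greater than $6$. By $(*)$, $g$ is geometrically a power map, totally ramified over $0$. Since $h$ has the same Galois closure, it has only one root, a contradiction.

**Suppose $g\cong h$.** Then $Y^+\to Y$ has degree $n$. The polynomial $h$ has at least two distinct roots, and each is a branch point. By $(*)$ there are exactly two, and $\infty$ is unramified. So $\deg h=n$, and $f$ has only two distinct roots, a contradiction.

**Suppose Lemma 6.1(b) holds.** The group $G$ is primitive and nonabelian on $\Phi$, so $g$ is not a proper power in $\bar k(Y)$. Thus $Y^+\to Y$ has degree $n$. Let $\tau$ generate an inertia group over $0$. Its cycle lengths on $\Lambda$ have greatest common divisor $1$. By $(*)$, its cycle lengths on $\Phi$ are divisible by $n$, with at most two exceptions, and the exceptional lengths are prime to $n$.

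If $r=1$, a cycle on $\Lambda$ has length $e<n$, and the pairs inside it form $\lfloor e/2\rfloor$ exceptional cycles. So $e\le5$. Then all cycles on $\Phi$ have length at most $20<n$. There are more than two of them, as $|\Phi|\ge45$. This is a contradiction.

If $r=2$, then $\tau$ has a cycle $c$ of odd length, so it preserves both blocks. Let $2^v$ be the exact power of $2$ dividing $n$. Since $2\ell\mid n$, the other block contains a cycle $c'$ whose length is not divisible by $2^v$. The cycles on $c\times c'$ are exceptional, so $|c|$ and $|c'|$ are prime to $n$. Hence every pair meeting $c$ or $c'$ lies in an exceptional cycle. Neither $c$ nor $c'$ fills its block, because $\ell\mid n$. So there are at least three exceptional cycles, a contradiction. ∎

## 7. All three values of $r$ occur

Work over $\mathbb C$, and let $\ell\ge11$ be prime. By Riemann's existence theorem there is a polynomial $u$ of degree $\ell$ whose finite branch points are $2$, $-2$ and a generic $c$, with the following branch cycles: an involution with one fixed point, an involution with three fixed points, and a transposition. To obtain them, colour the edges of a path on $\ell$ vertices alternately, and then give one edge a third colour.

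The monodromy group of $u$ is $\operatorname{Sym}(\ell)$, and $(u,u)$ is a minimal pair with $r=1$.

Let $T_r$ be the Chebyshev polynomial with $T_r(z+z^{-1})=z^r+z^{-r}$. The monodromy group of $T_r\circ u$ contains a transposition, so it contains $\operatorname{Sym}(\ell)^r$. For $r=4$, it permutes the blocks as the symmetries of a square. The table gives the Riemann–Hurwitz contributions for two orbits of $2$-subsets.

| Orbit | Degree | At $-2$ | At $2$ | At $T_r(c)$ | At $\infty$ | Genus |
|---|---|---|---|---|---|---|
| $r=2$, different blocks | $\ell^2$ | $\frac{\ell^2-\ell}{2}$ | $\frac{\ell^2-3}{2}$ | $\ell$ | $\ell^2-\frac{\ell+1}{2}$ | $0$ |
| $r=4$, adjacent blocks | $4\ell^2$ | $2\ell^2-\ell$ | $2\ell^2$ | $2\ell$ | $4\ell^2-\ell$ | $1$ |

Call these covers $g_2$ and $g_4$. For $r=4$, the pairs in opposite blocks give the cover $T_2\circ g_2$.

The pairs $(T_2\circ u,\,g_2)$ and $(T_2\circ g_2,\,g_4)$ are reducible, since the corresponding subsets may or may not meet. Every proper overgroup of either stabilizer contains $N=\operatorname{Alt}(\ell)^r$, and each stabilizer is transitive on the $N$-orbits of the other action. So both pairs are minimal, with $r=2$ and $r=4$ respectively. Over a suitable number field, the first pair also shows that the shape $q\circ u$ in Theorem 1.4(c) is needed.
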